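\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\mathfrak b}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Li}{\operatorname{Li}}

\title{Local limit theorem for TASEP on a ring in relaxation time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

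\begin{document}
\maketitle

\begin{abstract}
The totally asymmetric simple exclusion process (TASEP) with $N$ particles on a ring of $L$ sites reaches equilibrium at times of order $L^{3/2}$. We find the asymptotics of its individual transition probabilities in this time scale. Multiplied by $\binom LN$, they are approximated, uniformly over all pairs of configurations, by an explicit continuous and strictly positive function of the two rescaled height profiles. A similar result holds jointly with the current. It follows that the distance to equilibrium has a limit profile in total variation, in separation and in $L^\infty$, and that the corresponding mixing times are asymptotic to constant multiples of $L^{3/2}/\sqrt{\rho(1-\rho)}$, where $\rho=N/L$. It also follows that the periodic KPZ fixed point has an explicit transition density. At every positive time, its increments have a density with respect to the Brownian bridge which lies between two positive constants independent of the initial condition.
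\end{abstract}

\section{Introduction and results}

A particle system in the KPZ class on a ring of $L$ sites goes through three stages. While $t\ll L^{3/2}$, it does not feel that the ring is finite; for TASEP with flat or step initial condition this is the theorem of Baik and Liu \cite{BL16}. When $t\gg L^{3/2}$, it is in equilibrium; Schmid and Sly \cite{SS} proved that the total variation mixing time of TASEP has order $L^{3/2}$. The passage from KPZ dynamics to equilibrium happens in the relaxation time scale $t\asymp L^{3/2}$. In this scale the limit law of the height is known at one point \cite{Pro16,BL18,BLS22} and at finitely many space-time points \cite{BL19,BL21,BLL26}. The limiting field is called the periodic KPZ fixed point. Aggarwal, Corwin and Schmid \cite{ACS26} recently gave it a variational description and showed that it is also the limit of ASEP.

These limit theorems are statements of weak convergence. They do not say how far the system is from equilibrium at a given time, because that distance depends on the occupation of every single site. In this paper we describe the crossover at the finest possible level: we compute the asymptotic probability of going from any given configuration to any other.

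We work with the periodic TASEP. Its states are the \emph{height functions} $f:\Z\to\Z$ satisfying $f(x)-f(x-1)\in\{0,1\}$ and $f(x+L)=f(x)+N$. The increments form a configuration $\eta_f$ of $N$ particles on the ring. If the site $x$ is occupied and $x+1$ is empty, the particle jumps at rate $1$, and all the values $f(x+kL)$ decrease by $1$. Thus a height function records both the configuration and the integrated current. We write $P_t(f,g)$ for the transition probability of the height function and $P_t(\eta,\eta')$ for that of the configuration. The stationary law of the configuration is uniform. Throughout,
\begin{equation}\label{eq:scales}
\rho=\frac NL,\qquad \chi=\rho(1-\rho),\qquad \eps=\frac1{\sqrt{\chi L}},\qquad t=\frac{\tau L^{3/2}}{\sqrt\chi}.
\end{equation}
We fix $\rho_0\in(0,1/2)$ and always assume that $\rho_0\le\rho\le1-\rho_0$.

\subsection{The limiting kernel}

Let $\cU$ be the set of $1$-periodic upper semicontinuous functions $F:\R\to[-\infty,\infty)$ which are not identically $-\infty$. We use the topology of convergence of hypographs, as in \cite{MQR21,BLL26}. Thus $F_j\to F$ if $\limsup F_j(y_j)\le F(y)$ whenever $y_j\to y$, and if for each $y$ there are $y_j\to y$ with $F_j(y_j)\to F(y)$. This topology is metrizable, $\max F$ is continuous, Lipschitz functions are dense, and the sets $\{|\max F|\le R\}$ are compact.

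A function $F\in\cU$ enters the kernel through two Brownian functionals. Let $\bb_n$ be a standard Brownian bridge on $[0,n]$, write $\bb=\bb_1$, and set
\begin{equation}
m_n(F)=\E\max_{0\le y\le n}\big(F(y)-\bb_n(y)\big).
\end{equation}
For $0<|z|<1$ let $\cS_z=\{\xi\in\mathbb C: e^{-\xi^2/2}=z,\ \re\xi>0\}$. Let $W$ be a standard Brownian motion started at time $x$ from a height $h>\max F$, and let $T$ be the first time $y\ge x$ at which $W(y)\le F(y)$. For $\xi,\zeta\in\cS_z$ set
\begin{equation}\label{eq:Rlim}
\psi_F(x,h;\zeta)=\E\, e^{\zeta W(T)-\zeta^2T/2},\qquad
R_F(\xi,\zeta)=\int_0^1e^{\xi h+\xi^2x/2}\,\psi_F(x,h;\zeta)\,\dd x .
\end{equation}
The integral does not depend on $h$. Indeed, $\psi_F$ solves the backward heat equation for $h>\max F$, and $e^{\xi^2x/2}\psi_F$ is periodic in $x$. Hence $\int_0^1e^{\xi^2x/2}\psi_F\,\dd x$ is a bounded solution of $c''(h)=\xi^2c(h)$. Letting $h\downarrow\max F$ we find $|R_F(\xi,\zeta)|\le e^{\re(\xi+\zeta)\max F}$.

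For $F,K\in\cU$ and $\tau>0$ define
\begin{equation}\label{eq:Dlim}
D_z=\sum_{\substack{V,U\subset\cS_z\\ |V|=|U|<\infty}}(-1)^{|V|}\prod_{\xi\in V}\xi e^{\tau\xi^3/3}\prod_{\zeta\in U}\zeta^{-1}e^{\tau\zeta^3/3}\;\det R_F(V,U)\,\det R_K(V,U),
\end{equation}
where $R_F(V,U)$ is the submatrix with rows $V$ and columns $U$. This is the expansion of a Fredholm determinant. The large elements of $\cS_z$ have arguments close to $\pm\pi/4$. By Hadamard's inequality the series therefore converges absolutely, and locally uniformly for complex $\tau$ with $|\arg\tau|<\pi/4$. Finally, set
\begin{equation}\label{eq:q}
q_\tau(F,K)=-\frac1{\sqrt{2\pi}}\oint\exp\bigg(\frac1{\sqrt{2\pi}}\sum_{n\ge1}\frac{z^n}{n^{3/2}}\Big(m_n(F)+m_n(K)-\frac\tau n\Big)\bigg)D_z\,\frac{\dd z}{2\pi\ii},
\end{equation}
where the contour is a circle $|z|=r$ with $0<r<1$. The value does not depend on $r$, by Lemma~\ref{lm:conv} below. For example, when $F\equiv c$ and $K\equiv0$ the integrand is
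\[
(1-z)^{-1/2}\,e^{(c\Li_{3/2}(z)-\tau\Li_{5/2}(z))/\sqrt{2\pi}}\prod_{\xi\in\cS_z}\big(1-e^{2c\xi+2\tau\xi^3/3}\big).
\]
We also set $\bar q_\tau(F,K)=\int_\R q_\tau(F,K+c)\,\dd c$. Since $R_{F+c}=e^{c(\xi+\zeta)}R_F$ and $m_n(F+c)=m_n(F)+c$, we have $q_\tau(F+c,K-c)=q_\tau(F,K)$. So $\bar q_\tau$ sees its arguments only modulo constants.

For any function $G$ write $G^*(y)=-G(-y)$. For continuous periodic $G$ let
\begin{equation}
p_\tau(F,G)=q_\tau(F,G^*),\qquad \bar p_\tau(F,G)=\bar q_\tau(F,G^*).
\end{equation}

\subsection{Local limit theorem}

The rescaled profile of a height function $f$ is the periodic function $\hat f(y)=\eps(f(Ly)-Ny)$, linearly interpolated. The state at time $t$ is viewed in the frame which moves with the characteristics:
\begin{equation}\label{eq:frame}
g^\circ(x)=g(x+a_1)+a_2,\qquad a_1=\lfloor(1-2\rho)t\rfloor,\qquad a_2=\lfloor\chi t-\rho a_1\rfloor .
\end{equation}

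\begin{thm}[Local limit theorem]\label{thm:main}
Fix $0<\tau_0<\tau_1$. The following hold as $L\to\infty$, uniformly in $N$ and uniformly over all pairs of height functions $f,g$.
\begin{enumerate}
\item[(i)] Uniformly in $\tau\in[\tau_0,\tau_1]$,
\[
\eps^{-1}\binom LN P_t(f,g)=p_\tau\big(\hat f,\widehat{g^\circ}\big)+o(1).
\]
\item[(ii)] Uniformly in $\tau\ge\tau_0$,
\[
\binom LN P_t(\eta_f,\eta_g)=\bar p_\tau\big(\hat f,\widehat{g^\circ}\big)+o(1).
\]
\end{enumerate}
\end{thm}

No regularity is assumed of $f$ or $g$. Both may be step configurations, whose rescaled profiles oscillate by an amount of order $\sqrt L$. The next theorem shows that the error in (ii) is also a relative error.

\begin{thm}[Properties of the kernel]\label{thm:kernel}
The functions $q$ and $\bar q$ are continuous on $(0,\infty)\times\cU\times\cU$, and $q\ge0$. For each $\tau_0>0$ there are positive constants $c,C$ such that
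\begin{equation}\label{eq:twosided}
c\le\bar q_\tau(F,K)\le C,\qquad|\bar q_\tau(F,K)-1|\le Ce^{-c\tau}
\end{equation}
for all $\tau\ge\tau_0$ and $F,K\in\cU$. Moreover,
\begin{equation}\label{eq:CK}
\bar q_{\tau+\tau'}(F,K)=\E\big[\bar q_\tau(F,\bb^*)\,\bar q_{\tau'}(\bb,K)\big].
\end{equation}
\end{thm}

Thus after a time $\delta L^{3/2}$, however small the fixed number $\delta$ is, every configuration has a probability comparable to its stationary probability, whatever the starting point.

\subsection{Approach to equilibrium}

Write $u_t=\binom LNP_t$ on configurations, and let $\langle\cdot\rangle$ be the uniform average over $\eta'$. The total variation, separation and $L^\infty$ distances to equilibrium are
\[
d_{\rm TV}(t)=\max_\eta\tfrac12\big\langle|u_t(\eta,\eta')-1|\big\rangle,\qquad
d_{\rm sep}(t)=\max_{\eta,\eta'}\big(1-u_t(\eta,\eta')\big),\qquad
d_\infty(t)=\max_{\eta,\eta'}|u_t(\eta,\eta')-1|.
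\]

\begin{cor}[Limit profiles]\label{cor:profile}
Fix $\tau>0$ and let $L\to\infty$.
\begin{enumerate}
\item[(i)] If $\hat f\to F$ in $\cU$, then $\langle\Psi(u_t(\eta_f,\eta'))\rangle\to\E\,\Psi(\bar q_\tau(F,\bb))$ for every continuous $\Psi:[0,\infty)\to\R$. This covers the relative entropy and the $L^p$ distances for $p<\infty$.
\item[(ii)] The distances $d_{\rm TV}(t)$, $d_{\rm sep}(t)$ and $d_\infty(t)$ converge respectively to
\[
\max_F\tfrac12\E|\bar q_\tau(F,\bb)-1|,\qquad 1-\min_{F,K}\bar q_\tau(F,K),\qquad\max_{F,K}|\bar q_\tau(F,K)-1|.
\]
\item[(iii)] Each of these three functions of $\tau$ is continuous and takes every value $\delta\in(0,1)$ at exactly one point $\tau(\delta)$. The corresponding $\delta$-mixing time is $(\tau(\delta)+o(1))L^{3/2}/\sqrt{\rho(1-\rho)}$.
\end{enumerate}
\end{cor}

The best earlier result is that of Schmid and Sly \cite{SS}. They showed that the total variation mixing time lies between two constant multiples of $L^{3/2}$ and that there is no cutoff. We use their bounds in the proof. To our knowledge, the existence of a profile was open, and so was the order of the $L^\infty$ mixing time. Limit profiles are known for the symmetric exclusion process on a ring \cite{Lac16} and for ASEP on a segment \cite{BN22}. In both of those cases they describe the window of a cutoff.

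\subsection{Periodic KPZ fixed point}

Let $\nu$ be the law of $\bb+c$ on periodic continuous functions, where $c$ is distributed according to Lebesgue measure on $\R$.

\begin{cor}[Transition density]\label{cor:fp}
Let $h_t$ be the periodic TASEP started from $f$, and suppose that $\hat f\to G_0$ in $\cU$. For fixed $0=s_0<s_1<\dots<s_m$, the profiles $\widehat{h_t^\circ}$ at $\tau=s_1,\dots,s_m$ converge jointly in law, in the uniform topology, to the probability measure
\[
\prod_{j=1}^mp_{s_j-s_{j-1}}(G_{j-1},G_j)\,\nu(\dd G_j).
\]
In particular, the limit of $\widehat{h^\circ_t}-\widehat{h^\circ_t}(0)$ has the density $\bar p_\tau(G_0,\cdot)$ with respect to the Brownian bridge. This density lies between two positive constants which depend only on $\tau$.
\end{cor}

By the convergence theorem of Baik, Liao and Liu \cite{BLL26}, the limit is the periodic KPZ fixed point, up to the choice of units. So this process has a continuous transition density and is strong Feller. Modulo constants, its semigroup is Hilbert--Schmidt on $L^2$ of the Brownian bridge. For comparison, the KPZ fixed point on the line is locally absolutely continuous with respect to Brownian motion for general initial data \cite{SV21}, and boundedness of the density was proved for the narrow wedge by Dauvergne \cite{Dau24}.

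\begin{rmk}
We do not obtain a rate of convergence in Theorem~\ref{thm:main}, and we do not identify the maximizers in Corollary~\ref{cor:profile}. The proof starts from an exact formula for TASEP and does not apply to ASEP.
\end{rmk}

\subsection{Organization of the paper}

In Section~\ref{sec:formula} we rewrite the Bethe ansatz formula of \cite{BL18} so that $f$ and $g$ enter only through a random walk killed on their graphs. Hitting times were brought into the study of TASEP in \cite{MQR21}. On the ring, Baik, Liao and Liu \cite{BLL26} used them to represent the dependence of multi-point distributions on the initial condition; their energy and characteristic functions are the counterparts of the quantities in Lemmas~\ref{lm:energy} and~\ref{lm:R}. Mallick and Prolhac \cite{MP18} had earlier related Bethe eigenvectors to Brownian bridges. What we gain from the representation below is a bound that is uniform over both endpoints.

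This bound has the form $\exp(CX^{5/2})$, where $X$ measures the excess current, so it cannot be summed over the current. On the other hand, an excess $X$ has probability at most $\exp(-cX^{5/2})$. In Section~\ref{sec:proof} we play these two estimates against each other by cutting time into a bounded number of steps, and then prove the theorems. The estimates themselves are proved in Section~\ref{sec:lemmas}.

\section{Transition probability of periodic TASEP}\label{sec:formula}

\subsection{Bethe roots}

Fix $z$ with $0<|z|=r<1$, and consider the roots $v$ of
\begin{equation}\label{eq:bethe}
\Big(\frac v\rho\Big)^N\Big(\frac{1-v}{1-\rho}\Big)^{L-N}=z .
\end{equation}
They are simple, since the only nonzero critical value of the left-hand side is $1$. In terms of $\theta_v=\frac{(1-\rho)v}{\rho(1-v)}$, the equation reads $\theta^N=z(1-\rho+\rho\theta)^L$. By Rouch\'e's theorem there is a set $\cI$ of $N$ roots with $|\theta_v|<1$ and a set $\cO$ of $L-N$ roots with $|\theta_v|>1$. For each root define a function on $\Z^2$ by
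\[
\varphi_v(x,H)=\Big(\frac v\rho\Big)^H\Big(\frac{1-v}{1-\rho}\Big)^{x-H}.
\]
Then
\begin{equation}\label{eq:phi}
\varphi_v(x+L,H+N)=z\,\varphi_v(x,H),\qquad|\varphi_v(x,H)|=r^{x/L}|\theta_v|^{H-\rho x}.
\end{equation}

The particle with label $i$ is located at $x_i(f)=\min\{x:f(x)=i\}$. Put $\mathbf p_i(f)=(x_i(f),i)$. Our starting point is the formula of Baik and Liu \cite[Proposition 5.1]{BL18}:
\begin{equation}\label{eq:BL}
P_t(f,g)=(1-\rho)^{\sum_{i=1}^N(x_i(f)-x_i(g))}\oint_{|z|=r}\det\bigg[\sum_{v\in\cI\cup\cO}\frac{\varphi_v(\mathbf p_j(f))}{\varphi_v(\mathbf p_i(g))}\,\frac{ve^{-tv}}{L(v-\rho)}\bigg]_{i,j=1}^N\frac{\dd z}{2\pi\ii z}.
\end{equation}
(In \cite{BL18} the entries are $L^{-1}\sum_ww^{j-i+1}(w+1)^{x_j(f)-x_i(g)+i-j}e^{tw}/(w+\rho)$, summed over the roots of $w^N(w+1)^{L-N}=z^L$. We have set $w=-v$, renamed a constant multiple of $z^L$ as $z$, and rescaled rows and columns.)

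\subsection{A killed random walk}

Let $S$ be the random walk on $\Z^2$ with steps $(1,1)$ and $(1,0)$, taken with probabilities $\rho$ and $1-\rho$. Each $\varphi_v$ is harmonic for $S$. Start $S$ at a point $\mathbf p=(x,H)$ above $f$, that is, with $H>f(x)$. Let $T$ be the first time at which it is not above $f$. Then $T<\infty$ almost surely, and $S_T=\mathbf p_i(f)$ for some $i\in\Z$. If $v\in\cI$, then $\varphi_v(S)$ is bounded up to time $T$ by \eqref{eq:phi}. Hence
\begin{equation}\label{eq:stop}
\varphi_v(\mathbf p)=\E_{\mathbf p}\,\varphi_v(S_T),\qquad v\in\cI .
\end{equation}

Let $\beta_n=\binom{nL}{nN}\rho^{nN}(1-\rho)^{n(L-N)}$ be the probability that the walk goes from $(0,0)$ to $(nL,nN)$. Let $x\mapsto b_n(x)$ be its path conditioned on this event, extended by $b_n(x+nL)=b_n(x)+nN$. Define
\[
M_n(f)=\E\max_x\big(f(x)-b_n(x)\big),\qquad\mu(f)=\max_x\big(f(x)-\rho x\big).
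\]
The increments of $b_n$ over one period are exchangeable. Therefore $\E b_n(x)=\rho x$, and $b_n(\cdot+a)-b_n(a)$ has the same law as $b_n$. Also $\E\max_x|b_n(x)-\rho x|^2\le CnL$ by Doob's inequality. Consequently
\begin{equation}\label{eq:M}
M_n\big(f(\cdot+a)+a'\big)=M_n(f)+\rho a+a',\qquad 0\le M_n(f)-\mu(f)\le C\sqrt{nL}.
\end{equation}

Fix $N$ consecutive labels $i$, and let $\Phi_f$ be the square matrix $[\varphi_v(\mathbf p_i(f))]$ with $v\in\cI$.

\begin{lm}\label{lm:energy}
The quantity
\[
(1-\rho)^{\sum_ix_i(f)}\,\det\Phi_f\;\exp\Big(-\sum_{n\ge1}\frac{z^n}n\beta_nM_n(f)\Big)
\]
is nonzero and does not depend on $f$.
\end{lm}

\begin{proof}
If $x_i(f)=i$ for the chosen labels, then $\Phi_f=[(v/\rho)^i]$ is an invertible Vandermonde matrix. Any two height functions are connected by jumps and reversed jumps. So it suffices to compare $f$ with the function $f'$ obtained when particle $i$ jumps once.

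Let $\mathbf p=\mathbf p_i(f)$. This point is above $f'$, and $\mathbf p_i(f')=\mathbf p+(1,0)$. The matrices $\Phi_f$ and $\Phi_{f'}$ differ only in row $i$. Formula \eqref{eq:stop} for $f'$ expresses row $i$ of $\Phi_f$ as a combination of the rows of $\Phi_{f'}$. The walk can be killed at $\mathbf p_i(f')+k(L,N)$ only by a step $(1,0)$ from $\mathbf p+k(L,N)$. Thus
\[
\det\Phi_f=(1-\rho)\,\Gamma(z)\det\Phi_{f'},\qquad
\Gamma(z)=\sum_{k\ge0}z^k\,\prob_{\mathbf p}\big(S\text{ visits }\mathbf p+k(L,N)\text{ before time }T\big).
\]

For $H,H'\ge i$, let $Q'(H,H')$ be the probability that the walk goes from $(x_i(f),H)$ to $(x_i(f)+L,H'+N)$ while staying above $f'$. Deleting row and column $i$ gives the analogous matrix $Q$ for $f$. We have $\Gamma(z)=(I-zQ')^{-1}(i,i)$. Truncate the matrices at a large height; this does not affect any given coefficient of $\Gamma$. Cramer's rule then gives the standard loop expansion
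\[
\log\Gamma(z)=\log\frac{\det(I-zQ)}{\det(I-zQ')}=\sum_{n\ge1}\frac{z^n}n\big(\tr Q'^n-\tr Q^n\big).
\]
The path $H+b_n$ stays above $f$ exactly when $H>\max(f-b_n)$. Summing over $H$, we get $\tr Q'^n-\tr Q^n=\beta_n(M_n(f)-M_n(f'))$ once the truncation is high enough. These numbers lie in $[0,1]$, so the identity of power series holds for $|z|<1$.
\end{proof}

Since $\Phi_f$ is invertible, for each $u\in\cO$ there are unique numbers $R_f(v,u)$, $v\in\cI$, such that
\[
\psi_u:=\sum_{v\in\cI}R_f(v,u)\,\varphi_v
\]
agrees with $\varphi_u$ at all the points $\mathbf p_i(f)$, $i\in\Z$. By \eqref{eq:stop} and \eqref{eq:phi}, for $(x,H)$ above $f$,
\begin{equation}\label{eq:maxp}
\psi_u(x,H)=\E_{(x,H)}\,\varphi_u(S_T),\qquad|\psi_u(x,H)|\le r^{x/L}|\theta_u|^{\mu(f)}.
\end{equation}
This maximum principle is the source of all our uniform bounds. The next lemma recovers the coefficients from $\psi_u$.

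\begin{lm}\label{lm:R}
Let $\gamma:\R\to\R$ vanish near $-\infty$ and equal $1$ near $+\infty$. Set $\gamma_v(y)=v\gamma(y+\rho-1)+(1-v)\gamma(y+\rho)-\gamma(y)$. Then
\begin{equation}\label{eq:Rsum}
R_f(v,u)=\frac1{L(\rho-v)}\sum_{x=1}^L\sum_{H\in\Z}\frac{\psi_u(x,H)}{\varphi_v(x,H)}\,\gamma_v(H-\rho x).
\end{equation}
\end{lm}

\begin{proof}
Let $\Sigma(\gamma)$ be the double sum with $\psi_u$ replaced by $\varphi_{v'}$, where $v'\in\cI$. We must show that it equals $L(\rho-v)\mathbf 1_{v=v'}$.

The numbers $H-\rho x$ in the sum cover a lattice in $\R$ with constant multiplicity and total density $L$. This lattice contains $\rho$ and $\rho-1$. So for $v'=v$ the sum telescopes to $L(v(\rho-1)+(1-v)\rho)=L(\rho-v)$.

Now let $v'\ne v$. The function $\gamma_v(H-\rho x)/\varphi_v$ is the result of applying the adjoint generator of $S$ to $\gamma(H-\rho x)/\varphi_v$. Since $\varphi_{v'}$ is harmonic and $\varphi_{v'}/\varphi_v$ is periodic, summation by parts shows that $\Sigma$ vanishes on compactly supported functions. Hence $\Sigma(\gamma(\cdot-1))=\Sigma(\gamma)$. But shifting $H$ shows that $\Sigma(\gamma(\cdot-1))=(\theta_{v'}/\theta_v)\Sigma(\gamma)$, and $\theta_{v'}\neq\theta_v$. Thus $\Sigma(\gamma)=0$.
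\end{proof}

\subsection{The formula}

Note that $g^*(x)=-g(-x)$ is again a height function. Put $\omega(v)=e^{-tv}/(v-\rho)$.

\begin{prop}\label{prop:formula}
For all height functions $f,g$ and all $t\ge0$,
\begin{equation}\label{eq:exact}
\binom LNP_t(f,g)=-\beta_1\oint_{|z|=r}\exp\bigg(\sum_{n\ge1}\frac{z^n}n\beta_n\Big(M_n(f)+M_n(g^*)+1-\chi t-\frac{\chi t}{nL-1}\Big)\bigg)\Delta_z\,\frac{\dd z}{2\pi\ii},
\end{equation}
where
\begin{equation}\label{eq:Delta}
\Delta_z=\sum_{\substack{V\subset\cI,\ U\subset\cO\\|V|=|U|}}\frac{\prod_{u\in U}\omega(u)}{\prod_{v\in V}\omega(v)}\,\det R_f(V,U)\,\det R_{g^*}(V,U).
\end{equation}
\end{prop}

\begin{proof}
We have $\mathbf p_{1-i}(g^*)=(1,1)-\mathbf p_i(g)$, and therefore $1/\varphi_v(\mathbf p_i(g))=(\rho/v)\varphi_v(\mathbf p_{1-i}(g^*))$. Expand the determinant in \eqref{eq:BL} by the Cauchy--Binet formula as a sum over sets of $N$ roots. The term of the set $(\cI\setminus V)\cup U$, divided by the term of $\cI$, is the summand of \eqref{eq:Delta}. (The two minors carry the same sign.) Write the term of $\cI$, including the power of $1-\rho$, as $e^{-t\sum_{\cI}v}Y(f,g)$. We claim that, with $B=z\rho^N(1-\rho)^{L-N}=z\beta_1/\binom LN$,
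\begin{equation}\label{eq:Y}
Y(f,g)=-B\exp\Big(\sum_{n\ge1}\frac{z^n}n\beta_n\big(M_n(f)+M_n(g^*)+1\big)\Big),\qquad
\sum_{v\in\cI}v=\sum_{n\ge1}\frac{z^n}n\beta_n\frac{\chi nL}{nL-1}.
\end{equation}
This gives \eqref{eq:exact}. By Lemma~\ref{lm:energy} it suffices to check the first identity when $f=g=f_0$, where $x_i(f_0)=i$ for $1\le i\le N$. By analyticity we may take $z$ small.

Let $\Pi(y)=y^N(1-y)^{L-N}-B=\prod_{v\in\cI}(y-v)\prod_{u\in\cO}(u-y)$. At a root we have $\frac v{L(v-\rho)}=\frac{-B}{(1-v)\Pi'(v)}$. The product of the two Vandermonde determinants is $\prod_{v\neq v'}(v-v')/\prod_vv^{N-1}$. Therefore
\begin{equation}\label{eq:Y0}
Y(f_0,f_0)=\frac{(-B)^N}{\prod_vv^{N-1}(1-v)\prod_{v,u}(u-v)}=\frac{-B}{\prod_v(1-v)\prod_uu^{N+1}\prod_{v,u}(1-\theta_v/\theta_u)},
\end{equation}
with $v\in\cI$ and $u\in\cO$. For the second equality we used $B=v^N(1-v)^{L-N}$, the identity $u-v=u(1-v)(1-\theta_v/\theta_u)$, and $-B=\Pi(0)=\prod_v(-v)\prod_uu$.

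For $\phi$ analytic near $0$, Lagrange's formula gives
\[
\sum_{v\in\cI}\big(\phi(\theta_v)-\phi(0)\big)=\sum_{n\ge1}\frac{z^n}n\,[\theta^{nN-1}]\,\phi'(\theta)(1-\rho+\rho\theta)^{nL}.
\]
The choice $\phi=\rho\theta/(1-\rho+\rho\theta)$ yields the second identity of \eqref{eq:Y}. Next take $\phi=\log(1-\rho+\rho\theta)$ and $\phi=\theta^m$, and treat $\cO$ by the symmetry $(v,\rho)\to(1-v,1-\rho)$. Write $A=\sum_n\beta_nz^n/n$, and let $Z_n+nN$ be binomial with parameters $nL$ and $\rho$. We obtain
\begin{gather*}
\prod_v(1-v)=e^{-\rho A},\qquad\prod_uu=e^{-(1-\rho)A},\\
\sum_v\theta_v^m=\sum_n\frac{z^n}nm\,\prob(Z_n=-m),\qquad\sum_u\theta_u^{-m}=\sum_n\frac{z^n}nm\,\prob(Z_n=m).
\end{gather*}
Hence \eqref{eq:Y0} becomes
\begin{equation}\label{eq:Y1}
Y(f_0,f_0)=-B\exp\Big((N(1-\rho)+1)A+\sum_{k,l\ge1}\frac{z^{k+l}}{kl}C_{k,l}\Big),\qquad C_{k,l}=\sum_{m\ge1}m\,\prob(Z_k=-m)\prob(Z_l=m).
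\end{equation}

It remains to compute $M_n$ for $f_0$ and $f_0^*$. The function $f_0^*$ has slope $1$ on $[-N,0]$ and vanishes on $[0,L-N]$. So $f_0^*-b_n$ attains its maximum at a multiple of $L$. By Kac's formula \cite{Kac54} for the maximum of partial sums of exchangeable variables,
\[
\beta_nM_n(f_0^*)=\beta_n\sum_{k=1}^{n-1}\frac1k\,\E\big(kN-b_n(kL)\big)_+=\sum_{k=1}^{n-1}\frac{C_{k,n-k}}k .
\]
We have $C_{k,l}=C_{l,k}$, because $kN-b_{k+l}(kL)$ has mean zero. Symmetrizing in $k$ and $l$, we see that the double series in \eqref{eq:Y1} equals $2\sum_nz^n\beta_nM_n(f_0^*)/n$. Finally $f_0=f_0^*(\cdot-N)+N$, so $M_n(f_0)=M_n(f_0^*)+N(1-\rho)$ by \eqref{eq:M}. This proves \eqref{eq:Y}.
\end{proof}

\section{Proof of theorems}\label{sec:proof}

Set
\[
\widetilde P_t(f,g)=\eps^{-1}\binom LNP_t(f,g),\qquad X_t(f,g)=\eps\big(\mu(f)+\mu(g^*)-\chi t\big).
\]
Up to $O(\eps)$, the number $X_t(f,g)$ equals $\max\hat f-\min\widehat{g^\circ}$. We write $X_\pm=\max(\pm X,0)$. The next three lemmas are proved in Section~\ref{sec:lemmas}.

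\begin{lm}\label{lm:bound}
There is $C_1=C_1(\rho_0,\tau_1)$ such that for all large $L$, all $0<\tau\le\tau_1$ and all $f,g$,
\[
\widetilde P_t(f,g)\le\exp\big(C_1\tau^{-3/2}(1+X_+)^{5/2}-X_-\big),\qquad X=X_t(f,g).
\]
\end{lm}

\begin{lm}\label{lm:conv}
Let $L\to\infty$ along a sequence such that $\tau\to\tau_\infty\in(0,\infty)$, $\hat f\to F$ and $(\widehat{g^\circ})^*\to K$ in $\cU$. Then $\widetilde P_t(f,g)\to q_{\tau_\infty}(F,K)$, whichever radius $r\in(0,1)$ is used in \eqref{eq:q}.
\end{lm}

\begin{lm}\label{lm:tail}
There is $c_1=c_1(\rho_0)>0$ with the following property. For all $0<\tau_0<\tau_1$ there is $C\geq1$ such that for $L\ge C$, $\tau\in[\tau_0,\tau_1]$, all $f$ and all $0\le y\le L^{9/20}$,
\[
\sum_{g:\,X_t(f,g)\ge y}P_t(f,g)\le C\exp\big(-c_1\tau^{-3/2}y^{5/2}\big).
\]
\end{lm}

It is essential that the same power $\tau^{-3/2}y^{5/2}$ appears in Lemmas~\ref{lm:bound} and~\ref{lm:tail}, and that $C_1$ and $c_1$ do not depend on $\tau_0$.

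\subsection{A uniform bound}

If $f\to f'$ is a jump, so is $f'^*\to f^*$. Also, $f$ and $f^*$ admit the same number of jumps, because on a ring the patterns $10$ and $01$ occur equally often. Hence
\begin{equation}\label{eq:rev}
P_t(f,g)=P_t(g^*,f^*),\qquad X_t(f,g)=X_t(g^*,f^*).
\end{equation}
So Lemma~\ref{lm:tail} also bounds the sum over $f$ for fixed $g$. Let $y_L=\lfloor L^{9/20}\rfloor$.

\begin{prop}\label{prop:uniform}
There is $C=C(\rho_0,\tau_0,\tau_1)$ such that for $L\ge C$, $\tau\in[\tau_0,\tau_1]$ and all $f$,
\[
\widetilde P_t(f,g)\le Ce^{-|X_t(f,g)|}\quad\text{if }X_t(f,g)\le y_L,\qquad\qquad\sum_{g:\,X_t(f,g)>y_L}\widetilde P_t(f,g)\le e^{-L}.
\]
\end{prop}

\begin{proof}
The second bound follows from Lemma~\ref{lm:tail}, since $y_L^{5/2}\asymp L^{9/8}$ and $\binom LN\le2^L$. The first follows from Lemma~\ref{lm:bound} if $X=X_t(f,g)\le0$. So assume that $0<X\le y_L$.

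Fix an integer $n$ with $(n-2)c_1\ge16C_1+1$, and let $\tau'=\tau/n$. Write $P_t(f,g)$ as a sum over chains $f=k_0,k_1,\dots,k_n=g$ of the products $\prod_iP_{t/n}(k_{i-1},k_i)$. Put $X_i=X_{t/n}(k_{i-1},k_i)$. Since $\mu(k)+\mu(k^*)\ge0$ for every height function $k$, we have $\sum_iX_i\ge X$. So $X_{i_1}\ge X/n$ for some index $i_1$. Let $i_0$ minimize $X_i$ among the other indices, and let $m=\lfloor(X_{i_0})_+\rfloor$.

By Lemma~\ref{lm:tail}, the chains with $m\ge y_L$ contribute at most $Ce^{-cL^{9/8}}$ to $P_t(f,g)$. This is negligible. For given $i_0,i_1$ and $m<y_L$, the contribution is at most an entry of a product of $n$ nonnegative matrices. Each factor is $P_{t/n}$ restricted by one of the following conditions:
\[
X_{i_0}<m+1,\qquad X_{i_1}\ge X/n,\qquad(X_i)_+\ge m\quad(i\ne i_0,i_1).
\]
We bound factor $i_0$ by its largest entry, the earlier factors by their largest row sums, and the later factors by their largest column sums. By Lemmas~\ref{lm:bound} and~\ref{lm:tail} (with $\tau_0/n$ in place of $\tau_0$) and \eqref{eq:rev}, the contribution to $\widetilde P_t(f,g)$ is at most
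\[
C^{n}\exp\Big(\tau'^{-3/2}\big[C_1(m+2)^{5/2}-(n-2)c_1m^{5/2}-c_1(X/n)^{5/2}\big]\Big).
\]
Since $(m+2)^{5/2}\le16m^{5/2}$ for $m\ge1$, the sum over $i_0,i_1$ and $m$ is at most $C'e^{-cX^{5/2}}$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:kernel}}

\emph{Bounded $\tau$.} Every periodic Lipschitz function is a uniform limit of rescaled profiles, along any sequence $(L,N)$. Hence every pair $(F,K)\in\cU^2$ arises as a limit in Lemma~\ref{lm:conv}. It follows that $q\ge0$. A diagonal argument shows that $q$ is jointly continuous. By Proposition~\ref{prop:uniform},
\begin{equation}\label{eq:qtail}
q_\tau(F,K)\le Ce^{-|\max F+\max K|},\qquad\tau\in[\tau_0,\tau_1].
\end{equation}
Therefore $\bar q$ is finite and continuous.

Suppose that Theorem~\ref{thm:main}(i) fails along a sequence. Adding the same integer to $f$ and $g$ changes neither side, so we may assume that $|\max\hat f|\le1$. By Proposition~\ref{prop:uniform} and \eqref{eq:qtail}, $X_t(f,g)$ stays bounded. By compactness, $\tau$, $\hat f$ and $(\widehat{g^\circ})^*$ converge along a subsequence. This contradicts Lemma~\ref{lm:conv} and the continuity of $q$. Thus (i) holds.

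Next,
\[
\binom LNP_t(\eta_f,\eta_g)=\eps\sum_{j\in\Z}\widetilde P_t(f,g+j).
\]
By Proposition~\ref{prop:uniform}, the terms with $|X_t|>R$ contribute at most $Ce^{-R}+o(1)$. By (i) and the uniform continuity of $q$ on compact sets, the other terms form a Riemann sum for the integral defining $\bar q$. This proves (ii) for $\tau\in[\tau_0,\tau_1]$.

We apply this to the identity $u_{t+t'}(\eta,\eta'')=\langle u_t(\eta,\eta')u_{t'}(\eta',\eta'')\rangle$. The rescaled profile of a uniform configuration converges to $\bb$ modulo constants, and the frames \eqref{eq:frame} compose up to shifts of size $O(1)$. So we obtain \eqref{eq:CK}.

\emph{Large $\tau$.} Schmid and Sly \cite[Theorem 1.1]{SS} proved the following. For each $\delta\in(0,1)$ and all large $L$, the first time at which $d_{\rm TV}<\delta$ lies between two positive multiples of $L^2\min(N,L-N)^{-1/2}$, with constants depending only on $\delta$. By submultiplicativity, $d_{\rm TV}(t)\le Ce^{-c\tau}$ for all large $L$. Let $t_0$ correspond to $\tau_0$. We have shown that $u_{t_0}$ is bounded, and so for $t\ge t_0$
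\[
d_\infty(t)\le2\,d_{\rm TV}(t-t_0)\max u_{t_0}\le Ce^{-c\tau}.
\]
Letting $L\to\infty$ gives $|\bar q_\tau-1|\le Ce^{-c\tau}$. These two bounds extend Theorem~\ref{thm:main}(ii) to all $\tau\ge\tau_0$.

\emph{Positivity.} Fix $F,K\in\cU$. Since $\bar q_s(F,0)\to1$ as $s\to\infty$, there is a constant $c$ for which the function $s\mapsto q_s(F,c)$ is not identically zero. This function is real analytic on $(0,\infty)$, so its zeros form a discrete set. As $q$ is continuous and nonnegative, $\bar q_s(F,0)>0$ off this set. The same holds for $\bar q_s(0,K)$.

Given $\tau>0$, choose $s\in(0,\tau)$ with $\bar q_s(F,0)>0$ and $\bar q_{\tau-s}(0,K)>0$. The bridge $\bb$ lies in any given uniform neighborhood of $0$ with positive probability. Hence \eqref{eq:CK} and continuity give $\bar q_\tau(F,K)>0$. Since $\cU$ modulo constants is compact and $\bar q_\tau\to1$ uniformly, the lower bound in \eqref{eq:twosided} follows. \qed

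\subsection{Proof of Corollaries~\ref{cor:profile} and~\ref{cor:fp}}

Corollary~\ref{cor:profile}(i) follows from Theorem~\ref{thm:main}(ii), Donsker's theorem for bridges, and the fact that $\bb^*$ has the same law as $\bb$. Part (ii) follows in the same way, because rescaled profiles become dense in the compact space $\cU$ modulo constants.

For (iii), the three profiles are continuous and tend to $0$ as $\tau\to\infty$, by Theorem~\ref{thm:kernel}. The lower bound of \cite{SS} shows that the total variation profile tends to $1$ as $\tau\to0$. The other two profiles are larger, since $d_{\rm TV}\le d_{\rm sep}\le d_\infty$. It remains to show that each profile is strictly decreasing as long as it is positive. Fix $\tau'>0$, with corresponding time $t'$. For some $c\in(0,1)$ and all large $L$ we have $u_{t'}\ge c$. Thus $P_{t'}$ is $c$ times the uniform kernel plus $1-c$ times a doubly stochastic matrix. Each of the three distances then satisfies $d(t+t')\le(1-c)d(t)$, and this inequality passes to the limit.

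For Corollary~\ref{cor:fp}, give each function $\widehat{g^\circ}$ the mass $\eps/\binom LN$. The resulting measures converge to $\nu$, in the sense of weak convergence on each set where $|\min G|$ is bounded. With respect to this measure, $\widehat{h_t^\circ}$ has density $\widetilde P_t$. Theorem~\ref{thm:main}(i) and Proposition~\ref{prop:uniform} now give the claim for $m=1$. It holds for every convergent sequence of initial conditions, so the Markov property gives it for all $m$. The last assertion is \eqref{eq:twosided}. \qed

\section{Proof of lemmas in Section~\ref{sec:proof}}\label{sec:lemmas}

In Sections~\ref{sec:bound} and~\ref{sec:conv}, the constants $c$ and $C$ may depend on $\rho_0$, $r$ and $\tau_1$, and $L$ is large. For a root $v$ of \eqref{eq:bethe} write
\[
\theta_v=e^{s},\qquad|\im s|\le\pi,\qquad\sigma=\re s,\qquad\alpha_v=|\sigma|/\eps.
\]
Let $\kappa=r^{1/L}$ and $\Lambda(s)=\log(1-\rho+\rho e^s)-\rho s$. We use $\Lambda$ only for real $s$ and for small complex $s$. For a root with $s$ small,
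\begin{equation}\label{eq:Lambda}
z=e^{-L\Lambda(s)},\qquad v-\rho=\Lambda'(s),\qquad\varphi_v(x,H)=e^{s(H-\rho x)-x\Lambda(s)}.
\end{equation}

\subsection{Proof of Lemma~\ref{lm:bound}}\label{sec:bound}

\emph{Location of the roots.} By \eqref{eq:phi},
\begin{equation}\label{eq:moduli}
|v|=\rho\kappa e^{(1-\rho)\sigma},\qquad|1-v|=(1-\rho)\kappa e^{-\rho\sigma}.
\end{equation}
These two numbers differ by at most $1$, so $|\sigma|\le C$. The second identity says that $|1-\rho+\rho e^s|=\kappa^{-1}e^{\rho\sigma}$. Squaring it gives
\[
2\chi e^\sigma(1-\cos\im s)=e^{2\rho\sigma}\big(e^{2\Lambda(\sigma)}-\kappa^{-2}\big).
\]
Since $\Lambda(\sigma)\le\sigma^2/8$, we conclude that $\sigma^2\ge8|\log r|/L$ and $|\im s|\le C|\sigma|$. Also $v-\rho=\chi(e^s-1)/(1-\rho+\rho e^s)$. Thus
\begin{equation}\label{eq:roots}
\alpha_v^2\ge8\chi|\log r|,\qquad c\eps\alpha_v\le|v-\rho|\le C\eps\alpha_v,\qquad\#\{v:\alpha_v\le R\}\le CR^2.
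\end{equation}
For the last bound, note that $\Lambda$ takes each value at most twice near $0$, and that $L\Lambda(s)\in-\log z+2\pi\ii\Z$. This proves it when $\eps R$ is small. Otherwise it holds because there are only $L$ roots.

From $2\re v=1+|v|^2-|1-v|^2$ and \eqref{eq:moduli} we get
\[
\re v-\chi\sigma=c_\kappa+\chi\int_0^\sigma\big(\kappa^2e^{\Lambda(2\sigma')}-1\big)\dd\sigma',\qquad c_\kappa=\tfrac12+\kappa^2\big(\rho-\tfrac12\big).
\]
The integrand is at least $c\sigma'^2-C/L$. In view of \eqref{eq:scales},
\begin{equation}\label{eq:decay}
t\operatorname{sgn}(\sigma)\,\big(\re v-\chi\sigma-c_\kappa\big)\ge c\tau\alpha_v^3-C\tau\alpha_v .
\end{equation}

\emph{The matrix $R_f$.} Fix a smooth function $\gamma_0$ which equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Apply Lemma~\ref{lm:R} with $\gamma(y)=\gamma_0(\eps(y-\mu(f)))$. By Taylor's formula,
\begin{equation}\label{eq:taylor}
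\gamma_v(y)=\eps(\rho-v)\gamma_0'+\tfrac12\eps^2\big(v(1-\rho)^2+(1-v)\rho^2\big)\gamma_0''+O(\eps^3),
\end{equation}
where the derivatives are evaluated at $\eps(y-\mu(f))$. Hence $|\gamma_v|\le C\eps|\rho-v|$ by \eqref{eq:roots}. The sum \eqref{eq:Rsum} has at most $CL/\eps$ nonzero terms, and they all satisfy $\frac12\le\eps(H-\rho x-\mu(f))\le3$. So \eqref{eq:maxp} and \eqref{eq:phi} give
\begin{equation}\label{eq:Rbound}
|R_f(v,u)|\le Ce^{3\alpha_v}\,|\theta_u/\theta_v|^{\mu(f)}.
\end{equation}

\emph{The sum $\Delta_z$.} Consider a term of \eqref{eq:Delta} with $|V|=|U|=m$. We bound both minors by \eqref{eq:Rbound} and Hadamard's inequality, which costs a factor $m^m$. By the counting bound in \eqref{eq:roots}, the $j$th smallest $\alpha_v$ in $V$ satisfies $j\le C\alpha_v^2$. Therefore $m^m\le e^mm!\le\prod_{v\in V}C\alpha_v^2$. Now use $\mu(f)+\mu(g^*)=\chi t+X/\eps$ and \eqref{eq:decay}. The constant $c_\kappa$ cancels because $|V|=|U|$. Constants and powers of $\alpha_v$ can be absorbed in $e^{C\alpha_v}$. We find that the term has modulus at most
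\begin{equation}\label{eq:term}
\prod_{v\in V\cup U}\exp\big((X+C)\alpha_v-c\tau\alpha_v^3\big).
\end{equation}

Put $X'=X_++C$ and $R^2=2X'/(c\tau)$. The sum of \eqref{eq:term} over all $V$ and $U$ is at most $\prod_v(1+e^{X'\alpha_v-c\tau\alpha_v^3})$. The roots with $\alpha_v\le R$ contribute at most $CR^2(1+X'R)$ to the logarithm of this product. The others contribute at most $\sum_ve^{-c\tau\alpha_v^3/2}\le C\tau^{-2/3}$. Hence
\begin{equation}\label{eq:Dbound}
|\Delta_z|\le\exp\big(C\tau^{-3/2}(1+X_+)^{5/2}\big).
\end{equation}

\emph{Conclusion.} By Stirling's formula, $\beta_n\le C_0\eps/\sqrt n$ with an absolute constant $C_0$. By \eqref{eq:M}, the exponential in \eqref{eq:exact} has modulus at most $\exp(C_0|X|r/(1-r)+C)$. Choose $r=r(\rho_0)$ so small that $C_0r/(1-r)\le1$ and all $\alpha_v\ge1$. For $X\ge0$ the lemma follows from \eqref{eq:Dbound}.

For $X<0$, note that the term $V=U=\emptyset$ contributes nothing to \eqref{eq:exact}, since the exponential is analytic in the unit disc. Every other term involves at least two roots. So \eqref{eq:term} gives $|\Delta_z-1|\le e^{2X}\exp(C\tau^{-3/2})$, and the lemma follows in this case too. \qed

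\subsection{Proof of Lemma~\ref{lm:conv}}\label{sec:conv}

Fix any $r\in(0,1)$. Here $X$ is bounded, so the estimates above bound the integrand of \eqref{eq:exact} uniformly. They also show that the terms of $\Delta_z$ which contain a root with $\alpha_v>R$ have total modulus at most $Ce^{-R}$. It thus suffices to fix $z$ and take the limit in each factor of each term.

Put $k=(g^\circ)^*$, so that $\hat k\to K$ and $g^*=k(\cdot+a_1)+a_2$. Since $\rho a_1+a_2=\chi t+O(1)$, \eqref{eq:M} gives $M_n(g^*)=M_n(k)+\chi t+O(1)$. The map $(F,b)\mapsto\max(F-b)$ is continuous when $F$ varies in $\cU$ and $b$ varies in the uniform topology. By Donsker's theorem for bridges and the moment bound before \eqref{eq:M}, we get $\eps M_n(f)\to m_n(F)$ and $\eps M_n(k)\to m_n(K)$. Also $\beta_n/\eps\to(2\pi n)^{-1/2}$ and $\eps\chi t=\tau L$. So the exponential in \eqref{eq:exact} tends to the one in \eqref{eq:q}, and $\beta_1/\eps\to(2\pi)^{-1/2}$.

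We have $L\Lambda(\eps\xi)\to\xi^2/2$ locally uniformly. By Hurwitz's theorem, the bounded values of $s/\eps$ converge to the points $-\xi$ for $v\in\cI$ and to the points $\zeta$ for $u\in\cO$, where $\xi,\zeta\in\cS_z$. By translation,
\[
R_{g^*}(v,u)=R_k(v,u)\,\frac{\varphi_u(-a_1,a_2)}{\varphi_v(-a_1,a_2)}.
\]
From the Taylor series of $\Lambda$ one checks that $\Lambda'(s)=\chi s+(1-2\rho)\Lambda(s)-\chi^2s^3/3+O(s^4)$. With \eqref{eq:Lambda}, this yields for each root with $s=O(\eps)$
\[
e^{-t(v-\rho)}\varphi_v(-a_1,a_2)=\exp\big(\tau(s/\eps)^3/3+o(1)\big).
\]
Therefore
\[
\frac{\omega(u)\varphi_u(-a_1,a_2)}{\omega(v)\varphi_v(-a_1,a_2)}\to-\frac\xi\zeta\,e^{\tau_\infty(\xi^3+\zeta^3)/3},
\]
in agreement with \eqref{eq:Dlim}.

It remains to show that $R_f(v,u)\to R_F(\xi,\zeta)$; the same argument applies to $k$. By \eqref{eq:taylor}, $\gamma_v/(\eps(\rho-v))$ converges uniformly to $\gamma_0'+\gamma_0''/(2\xi)$, a function of integral $1$. We claim that \eqref{eq:Rsum} tends to
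\begin{equation}\label{eq:Rint}
\int_\R\int_0^1e^{\xi h+\xi^2x/2}\,\psi_F(x,h;\zeta)\Big(\gamma_0'+\frac{\gamma_0''}{2\xi}\Big)(h-\max F)\,\dd x\,\dd h=R_F(\xi,\zeta).
\end{equation}

To see this, start $S$ from a uniformly chosen point with $1\le x\le L$ and $\frac12\le\eps(H-\rho x-\mu(f))\le3$. By the theorems of Donsker and Skorokhod, we may assume that almost surely the rescaled starting point converges to a uniformly distributed point $(x,h)$, and the rescaled walk converges locally uniformly to a Brownian motion $W$ started there. For $\delta\ge0$, let $T_\delta$ be the first $y\ge x$ with $W(y)+\delta\le F(y)$. Let $T^L$ be the first coordinate of $S_T$ divided by $L$.

The first condition in the definition of $\hat f\to F$ gives $\liminf T^L\ge T_0$. The second gives $\limsup T^L\le T_\delta$ for each $\delta>0$. Given $x$ and the increments of $W$, the hitting time is a monotone function of the starting height, and so it is continuous at almost every height. As $h$ has a density, $T^L\to T_0$ almost surely. By \eqref{eq:Lambda}, $\varphi_u(S_T)\to e^{\zeta W(T_0)-\zeta^2T_0/2}$, and the convergence is bounded by \eqref{eq:phi}. Together with \eqref{eq:maxp}, this proves \eqref{eq:Rint}. \qed

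\subsection{Proof of Lemma~\ref{lm:tail}}

The exponent $5/2$ was found by Derrida and Lebowitz \cite{DL98} for the current on a ring at large times. It also appears in the work of Ganguly and Hegde \cite{GH23} on last passage times confined to a strip. We need a version which holds at all densities and for all endpoints at once. The proof adapts the construction of many disjoint paths from \cite{BGHH22,GH23}. In this subsection, constants depend only on $\rho_0$ unless stated otherwise.

\subsubsection{Last passage percolation}

We use the standard correspondence with periodic last passage percolation; see \cite[Section 3.1]{BL16}. To a point $(x,H)$ with $H\le f(x)$ attach the time that particle $H$ waits at site $x$ once site $x+1$ is empty. These weights are exponential with mean $1$. They are invariant under translation by $(L,N)$ and otherwise independent. A \emph{directed path} takes steps $(1,0)$ and $(-1,-1)$, and its weight is the sum of the weights of its points other than the last. If $h_t(x)<H$, then every directed path from a point of the graph of $f$ to $(x,H)$ has weight at most $t$.

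In the coordinates $\mathbf q=(\mathbf q_1,\mathbf q_2)=(x-H,-H)$, directed paths are the usual up-right paths. Let $\mathsf G(\mathbf q)$ be the maximal weight of a path from $0$ to $\mathbf q$ in an i.i.d.\ environment, and let $d(\mathbf q)=(\sqrt{\mathbf q_1}+\sqrt{\mathbf q_2})^2$. We use two known estimates. If $\mathbf q_2/\mathbf q_1$ lies in a fixed compact subset of $(0,\infty)$, then for all $a\ge0$
\begin{gather}
\prob\big(\mathsf G(\mathbf q)\le d(\mathbf q)-a|\mathbf q|^{1/3}\big)\le Ce^{-ca},\label{eq:E1}\\
\prob\big(\text{the maximal path goes farther than $a|\mathbf q|^{2/3}$ from the segment $[0,\mathbf q]$}\big)\le Ce^{-ca}.\label{eq:E2}
\end{gather}
For \eqref{eq:E1} see \cite{LR10} or \cite[Lemma 2.1]{BL16}. Estimate \eqref{eq:E2} goes back to \cite[Theorem 11.1]{BSS14}; see \cite{BGZ21,BBB23} for exponential weights. Both are known with better exponents.

It is convenient to use the linear coordinates
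\[
\cT=-\frac{H-\rho x}\chi=\frac{\mathbf q_1}{1-\rho}+\frac{\mathbf q_2}\rho,\qquad\lambda=x-(1-2\rho)\cT .
\]
The coordinate $\cT$ increases strictly along directed paths. The period is $(\lambda,\cT)=(L,0)$. We have $d\le\cT$, with equality when $\lambda=0$. Hence $d\ge\cT-C\lambda^2/\cT$ in a cone $|\lambda|\le c\cT$. Define the \emph{deficit} of a path as its increment of $\cT$ minus its weight. Deficits add under concatenation, and a deficit never exceeds the increment of $\cT$.

A \emph{step of scale $w$} is a pair of lattice points whose difference satisfies $\frac12w^{3/2}\le\cT\le3w^{3/2}$ and $|\lambda|\le3w$. Its deficit is the least deficit of a directed path which joins the two points and stays within $w/4$, in the $\lambda$ direction, of the segment between them.

\begin{lm}\label{lm:step}
There are $w_0,c,C$ such that for $w_0\le w\le L$ and $a\geq0$, the deficit of a step of scale $w$ exceeds $a\sqrt w$ with probability at most $Ce^{-ca}$.
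\end{lm}

\begin{proof}
The strip contains no two points which differ by a period, so we may work in an i.i.d.\ environment. Let $\delta$ be a small constant. We may assume that $1/\delta\le a\le3w$. Cut the segment into $m=\lceil(\delta a)^{3/2}\rceil$ nearly equal pieces, using lattice points within $O(1)$ of it. The pieces have $\cT$-length about $\ell\asymp w^{3/2}/m\ge c\delta^{-3/2}$. Each of them lies in the cone above and satisfies $\lambda^2/\cT\le C\ell^{1/3}$.

Let $\ell^{1/3}\zeta_i$ be the deficit of the unrestricted maximal path of the $i$th piece. The $\zeta_i$ are independent, and $\E e^{c\zeta_i}\le C$ by \eqref{eq:E1}. So their total deficit exceeds $a\sqrt w$ with probability at most $C^me^{-cam^{1/3}}$. This is at most $e^{-c'a}$ for small $\delta$, because $m^{2/3}\le2\delta a$. By \eqref{eq:E2}, one of these paths leaves the strip with probability at most $Cme^{-cm^{2/3}}\le C'e^{-c'a}$.
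\end{proof}

\subsubsection{One endpoint}

By enlarging the constant $C$ in Lemma~\ref{lm:tail}, we may assume that $y$ and $L$ are large in terms of $\tau_0$ and $\tau_1$. Let $k=\lfloor c_2y/\tau\rfloor$, where $c_2$ is a small constant chosen below. Then $\tau^2k$ is large, and $k/L$ is small. Let $\mathbf q^0$ be a point of the graph of $f$ at which $f(x)-\rho x$ is maximal. We measure $\lambda$ and $\cT$ from $\mathbf q^0$.

Fix a lattice point $\mathbf q$ with $t/2\le\cT(\mathbf q)\le2t$ and $|\lambda(\mathbf q)|\le L$. We claim that
\begin{equation}\label{eq:oneend}
\prob\big(\text{every directed path from $\mathbf q^0$ to $\mathbf q$ has deficit greater than }y\sqrt L/2\big)\le e^{-c\tau k^{5/2}}.
\end{equation}

Choose $\bar w=2^Jw_0$ with $L/(8k)<\bar w\le L/(4k)$, and let $A_0$ be a large constant. We define a spacing function $\varsigma$ on $[A_0kw_0,\cT(\mathbf q)-A_0kw_0]$, symmetric about the midpoint of this interval. It starts at $w_0$. For $w=w_0,2w_0,\dots,\bar w/2$ in turn, it grows linearly from $w$ to $2w$ over an interval of length $kw^{3/2}$. After that it stays equal to $\bar w$ up to the midpoint. The growth is over by $\cT=Ck\bar w^{3/2}\le CL^{3/2}k^{-1/2}\le\cT(\mathbf q)/4$. For $1\le j\le k$, the $j$th \emph{lane} is the curve
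\[
\lambda=\frac{\lambda(\mathbf q)}{\cT(\mathbf q)}\,\cT+j\,\varsigma(\cT).
\]

Cut each interval on which $\varsigma$ varies between $w$ and $2w$ into $k$ equal parts. Cut the middle interval into $n_*\asymp\tau k^{3/2}$ equal parts of length between $\bar w^{3/2}$ and $2\bar w^{3/2}$. Replace the points of subdivision on each lane by lattice points within $O(1)$ of them. Since $L\sqrt{\bar w}/t\le C/(\tau\sqrt k)$ is small, each lane becomes a sequence of steps. There are $2k$ steps of each scale $w<\bar w$, and $n_*$ steps of scale $\bar w$.

The paths allowed in these steps stay within $\varsigma/4+O(1)$ of their lane, and all the lanes lie in a strip of $\lambda$-width $L/2$. So distinct steps use disjoint sets of weights, even modulo the period, provided $w_0$ is large. Their deficits are therefore independent.

Let $D_j$ be the sum of the deficits in lane $j$. By Lemma~\ref{lm:step} and Jensen's inequality, a step of scale $w$ contributes a factor at most $\exp(C\sqrt{w/\bar w})$ to $\E\exp(cD_j/\sqrt{\bar w})$. This expectation is thus at most $e^{C(n_*+k)}\le e^{C'n_*}$. Hence $\prob(D_j>C''n_*\sqrt{\bar w})\le e^{-n_*}$. Now $n_*\sqrt{\bar w}\asymp\tau k\sqrt L$, so we can fix $c_2$ such that $C''n_*\sqrt{\bar w}\le y\sqrt L/4$.

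If $A_0$ is large, the ends of each lane can be joined to $\mathbf q^0$ and $\mathbf q$ by directed paths. These add at most $3A_0kw_0\le y\sqrt L/4$ to the deficit. So the event in \eqref{eq:oneend} forces $D_j>y\sqrt L/4$ for all $k$ lanes, which has probability at most $e^{-kn_*}$. This proves \eqref{eq:oneend}.

\subsubsection{All endpoints}

Let $t'=t+y/(\chi\eps)$, so that $t'\le2t$. Suppose that $X_t(f,h_t)\ge y$. Then $h_t(x)-\rho x\le\mu(f)-\chi t'$ for some $x$. The point $\mathbf q=(x,H)$ in this column with $t'-2/\chi<\cT\le t'-1/\chi$ satisfies $H>h_t(x)$. By periodicity we may assume that $|\lambda(\mathbf q)|\le L/2$. Every directed path from $\mathbf q^0$ to $\mathbf q$ has weight at most $t$, and so has deficit greater than $y/(\chi\eps)-2/\chi>y\sqrt L$. It therefore suffices to show that, with high probability, every point of the set
\[
\mathcal Q=\{t'-2/\chi<\cT\le t'-1/\chi,\ |\lambda|\le L/2\}
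\]
is reached from $\mathbf q^0$ with deficit at most $y\sqrt L$.

Let $w_*$ be the smallest number of the form $2^jw_0$, $j\geq0$, which is at least $Lk^{-12}$. For $w=w_0,2w_0,\dots,w_*$, let \emph{level $w$} consist of lattice points within $O(1)$ of the points
\[
\lambda\in w\Z\cap[-3L/4,3L/4],\qquad\cT=t'-A_0w_0-\sum_{w'<w}w'^{3/2},
\]
where the sum runs over the same dyadic scales. Each point of a level $w<w_*$ is joined to a nearest point of level $2w$ by a step of scale $w$. Each point of $\mathcal Q$ is reached from level $w_0$ with deficit at most $A_0w_0$.

There are at most $CL/w$ steps of scale $w$, and $L/w\ge k^{12}$ for $w<w_*$. By Lemma~\ref{lm:step}, outside an event of probability
\[
\sum_{w<w_*}C\,\frac Lw\,e^{-c(L/w)^{1/4}}\le Ce^{-c'k^3},
\]
every step of scale $w$ has deficit at most $\sqrt w\,(L/w)^{1/4}$. Then every point of $\mathcal Q$ is reached from level $w_*$ with deficit at most $C\sqrt L\le y\sqrt L/2$.

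Level $w_*$ has at most $Ck^{12}$ points, and \eqref{eq:oneend} applies to each of them. Altogether,
\[
\prob\big(X_t(f,h_t)\ge y\big)\le Ck^{12}e^{-c\tau k^{5/2}}+Ce^{-c'k^3}.
\]
When $y$ is large in terms of $\tau_0$ and $\tau_1$, the right-hand side is at most $e^{-c\tau k^{5/2}/2}\le\exp(-c_1\tau^{-3/2}y^{5/2})$, where $c_1$ depends only on $\rho_0$. \qed

\end{document}
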